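\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{hyp}[thm]{Hypothesis}

\renewcommand{\theenumi}{(\alph{enumi})}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\codim}{\operatorname{codim}}

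\title{Non-admissible Groups over Rational Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A finite group is admissible over a field $F$ if it is the Galois group of a maximal subfield of a central division algebra over $F$. We show that not every finite group is admissible over $\Q(t)$. The order of a Sylow $2$-subgroup of an admissible group is bounded by a fixed power of its exponent, so that only finitely many symmetric and alternating groups occur. We also find non-admissible groups over every rational function field over a number field. The proof combines a bound on the period of a crossed product with a bound on its index, which we obtain by the circle method.
\end{abstract}

\maketitle

%------------------------------------------------------------
\section*{Introduction}
%------------------------------------------------------------

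The subject of this paper is the inverse Galois problem for division algebras. We prove an analog for $\Q(t)$ of two known restrictions on the groups that can occur:
\begin{itemize}
\item Schacher's theorem on crossed product division algebras over $\Q$, and
\item the theorem of Reddy and Suresh that some finite groups fail to occur over $\Q_p(t)$.
\end{itemize}

A finite group $G$ is \emph{admissible} over a field $F$ if some Galois extension of $F$ with group $G$ is a maximal subfield of a central division algebra over $F$. Equivalently, some $G$-crossed product with center $F$ is a division algebra. The notion is due to Schacher (\cite{Sch}). He showed that every finite group is admissible over some number field, but that a group admissible over $\Q$ has metacyclic Sylow subgroups. Sonn proved the converse for solvable groups (\cite{Sonn}).

Restrictions are also known over two-dimensional fields that have a complete local structure. In residue characteristic zero and with algebraically closed residue field, the admissible groups have been classified for curves over complete discretely valued fields (\cite{HHK}) and for two-dimensional complete local domains (\cite{NP}). Reddy and Suresh gave necessary conditions for $p$-adic curves, and exhibited a group that is not admissible over $\Q_p(t)$ (\cite{RS}).

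Admissibility over $\Q(t)$ was studied in the 1990s by Fein, Saltman, and Schacher (\cite{FSS}, \cite{FS1}, \cite{FS2}). Here the known results produce admissible groups. Sylow subgroups need not be metacyclic (see Example~\ref{ex rank four}), and there are groups that are admissible over $\Q(t)$ but not over $\Q((t))$ (\cite{FS2}). That work left open whether \emph{every} finite group is admissible over $\Q(t)$, and we know of no group that has since been excluded. The results over $\Q_p(t)$ do not decide the matter, because the index of an algebra can drop on passing to $\Q_p(t)$. We give a negative answer (see Theorem~\ref{thm main} and Corollary~\ref{cor groups}):

\begin{thm*}
Let $G$ be admissible over $\Q(t)$, and let $P$ be a Sylow $2$-subgroup of $G$, of exponent $e$. Then $|P|\le 2e^{30}$. In particular, $(\Z/2\Z)^m$ is not admissible over $\Q(t)$ for $m\ge 32$, and neither $S_m$ nor $A_m$ is admissible over $\Q(t)$ for $m\ge 218$.
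\end{thm*}

A bound of the same shape holds over $\Q(t_1,\dots,t_n)$. Over an arbitrary number field, we exclude large elementary abelian $2$-groups over the function fields of rationally connected varieties, of K3 surfaces, and of curves with finite Tate--Shafarevich group (Theorem~\ref{thm general}). Our results concern the prime $2$ only; they say nothing about groups of odd order. We do not expect the constants to be sharp.

The proof compares the period and the index of a crossed product. A computation with residues shows that the $2$-part of the period divides $e^2$. Over $\Q$ this would finish the argument, since period and index agree there. Over $\Q(t)$ we need a bound for the index in terms of the period. For curves over number fields, such bounds were obtained in \cite{LPS} assuming Colliot-Th\'el\`ene's conjecture on zero-cycles. (We also recall an announcement by Suresh on the $u$-invariant of such fields; we have not verified it and do not use it.) To make the theorem unconditional, we prove the bound that we need. Following Leep's treatment of $p$-adic function fields (\cite{Leep}), this comes down to finding zeros of odd degree for systems of quadratic forms over a number field, with the number of variables proportional to the number of forms.

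For smooth complete intersections, the circle method is known to work in that range, by results of Rydin Myerson (\cite{RM}) and of Kim and Yeon (\cite{KY}). The systems that arise from function fields are singular and contain forms of small rank. We therefore replace Rydin Myerson's lower bound on the rank by an upper bound on the dimension of each rank locus. The argument refines his repulsion principle, which has antecedents in work of Bentkus and G\"otze and of M\"uller. We apply it one scale at a time, in a way modeled on the recovery of unknown syndromes in the decoding method of Feng and Rao (\cite{FR}).

The algebraic part of the argument also uses known ideas. Minimal models of $p$-adic systems of quadratic forms come from \cite{BLM} and \cite{HB}. Kempf's theorem is used to descend rank conditions on tensors in \cite{Der}, and tangent spaces to rank loci are used for a similar purpose in \cite{AKZ} and \cite{CM}. Semistability and minimal models have recently been applied to systems of cubic forms in \cite{Cub}.

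\medskip

The paper is arranged in three sections and an appendix. Section~\ref{sec balanced} defines balanced systems of quadratic forms, bounds their rank loci, and constructs local zeros. Section~\ref{sec zeros} proves a mean value estimate and deduces the existence of global zeros. Section~\ref{sec adm} bounds the index and the period of a crossed product and proves the results on admissibility. The routine part of the circle method is carried out in the appendix.

%------------------------------------------------------------
\section{Balanced systems of quadratic forms}\label{sec balanced}
%------------------------------------------------------------

In this section we study systems in which only a few forms can vanish on a subspace of small codimension. We show that such a system has few members of small rank. We then deduce that a semistable system in enough variables over a number field acquires nonsingular local zeros after an extension of odd degree.

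A \emph{system} over a commutative ring is a tuple $Q=(Q_1,\dots,Q_r)$ of quadratic forms in $N$ variables, with $r\ge 1$. For $\alpha=(\alpha_1,\dots,\alpha_r)$ we write $\alpha\cdot Q=\sum\alpha_lQ_l$, and we define a symmetric matrix $M_\alpha$ by
\[
y^{\mathsf T}M_\alpha x=\alpha\cdot Q(x+y)-\alpha\cdot Q(x)-\alpha\cdot Q(y).
\]
Over a field, a common zero $x$ is \emph{nonsingular} if the Jacobian matrix has rank $r$ at $x$; i.e., if $M_\alpha x\ne0$ for all $\alpha\neq0$. The systems \emph{equivalent} to $Q$ are those of the form $BQ(Ax)$ with $A\in\mathrm{GL}_N$ and $B\in\mathrm{GL}_r$. For a system over $\C$ and an integer $\rho\ge0$, we put
\[
Z_\rho=\{\alpha\in\C^r\mid \rk M_\alpha\le\rho\}.
\]

\subsection{Rank loci}

\begin{Def}
A system $Q$ over a field $E$ is \emph{balanced} if
\[
\codim U\ \ge\ \frac{N}{2r}\,\dim W
\]
for all subspaces $U\subseteq E^N$ and $W\subseteq E^r$ such that $\alpha\cdot Q$ vanishes on $U$ for every $\alpha\in W$.
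\end{Def}

\begin{lem}\label{lem rank loci}
Let $Q$ be a balanced system over a perfect field $E$, with $\lambda:=N/(2r)>1$. Let $Y_\rho$ be the Zariski closure of $\{\alpha\in E^r\mid\rk M_\alpha=\rho\}$.
\begin{enumerate}
\item\label{rank a} If $E$ has characteristic different from $2$, then $\dim Y_\rho\le\rho/\lambda$. In characteristic $2$, we have $\dim Y_\rho\le\rho/(\lambda-1)$.
\item\label{rank b} If $\alpha\ne0$, then $M_\alpha\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
For \ref{rank a} we may assume that $Y_\rho$ is non-empty. Choose $\alpha\in E^r$ with $\rk M_\alpha=\rho$ on a component of maximal dimension. Let $W\subseteq E^r$ be the Zariski tangent space of $Y_\rho$ at $\alpha$, so that $\dim W\ge\dim Y_\rho$. Let $U=\ker M_\alpha$, which has codimension $\rho$. In a basis adapted to $U$ we have $M_\alpha=\operatorname{diag}(A,0)$, with $A$ invertible of size $\rho$.

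For $\beta\in W$, the minors of size $\rho+1$ of $M_\alpha+\epsilon M_\beta$ vanish modulo $\epsilon^2$. For $i,j>\rho$, the minor with rows $1,\dots,\rho,i$ and columns $1,\dots,\rho,j$ is $\epsilon\det(A)(M_\beta)_{ij}$ modulo $\epsilon^2$. So the bilinear form $M_\beta$ vanishes on $U\times U$.

If the characteristic is not $2$, then $\beta\cdot Q$ vanishes on $U$ for all $\beta\in W$, and hence $\rho\ge\lambda\dim W$. In characteristic $2$, the restriction of $\beta\cdot Q$ to $U$ is the square of a linear form, because $E$ is perfect. Letting $\beta$ run through a basis of $W$, we obtain a subspace of codimension at most $\rho+\dim W$ on which all these forms vanish. Hence $\rho+\dim W\ge\lambda\dim W$.

For \ref{rank b}, note that if $M_\alpha=0$ then $\alpha\cdot Q$ vanishes on a subspace of codimension at most one. Since $\lambda>1$, this forces $\alpha=0$.
\end{proof}

\begin{lem}\label{lem finite field}
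Let $Q$ be a system over $\F_q$ with $M_\alpha\neq0$ for $\alpha\neq0$. Suppose that for every $\rho\ge1$ there are at most $Cq^{\rho/4}$ vectors $\alpha\in\F_q^r$ with $\rk M_\alpha=\rho$. If $q$ is sufficiently large in terms of $C$ and $N$, then $Q$ has a nonsingular zero over $\F_q$.
\end{lem}

\begin{proof}
Let $\psi$ be a non-trivial additive character, and let $U\subseteq\F_q^N$ have codimension $\rho$. The number of zeros of $Q$ in $U$ is
\[
n(U)=q^{-r}\sum_{\beta\in\F_q^r}\ \sum_{x\in U}\psi(\beta\cdot Q(x)).
\]
Expanding the square of its absolute value shows that the inner sum is bounded by $|U|q^{-s/2}$, where $s$ is the rank of the bilinear form $M_\beta$ on $U$. This holds in every characteristic. Moreover $s\ge\rk M_\beta-2\rho$.

For $\rho=0$, separating the term $\beta=0$ gives $n(\F_q^N)=q^{N-r}(1+O(q^{-1/4}))$. In general,
\[
n(U)\ll q^{N-\rho-r}\sum_{\rho'=0}^{N}q^{\rho'/4-\max(0,\rho'-2\rho)/2}\ll q^{N-r-\rho/2},
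\]
with implied constants depending only on $C$ and $N$. Every singular zero lies in $\ker M_\alpha$ for some non-zero $\alpha\in\F_q^r$. So the number of singular zeros is
\[
\ll\sum_{\rho=1}^N q^{\rho/4}q^{N-r-\rho/2}\ll q^{N-r-1/4},
\]
which is less than $n(\F_q^N)$ for large $q$.
\end{proof}

To verify the hypothesis of this lemma we use a standard bound. An affine variety of dimension $\delta$ over $\overline{\F}_q$ has at most $Cq^\delta$ points with coordinates in $\F_q$, where $C$ is the sum of the degrees of its components. By B\'ezout's inequality, $C\le N^r$ if the variety is defined in $r$-space by equations of degree at most $N$.

\subsection{Semistable systems and local zeros}

A system $Q$ over a field of characteristic zero is \emph{semistable} if $\Delta(Q)\ne0$ for some homogeneous $\mathrm{SL}_N\times\mathrm{SL}_r$-invariant polynomial $\Delta$ of degree $m>0$ in the coefficients. The invariants are spanned by those defined over $\Q$, so we may take $\Delta$ to have integer coefficients. After replacing $\Delta$ by a power, we may also assume that $Nr$ divides $m$. Then
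\begin{equation}\label{eq Delta}
\Delta\bigl(BQ(Ax)\bigr)=\det(A)^{2m/N}\det(B)^{m/r}\Delta(Q).
\end{equation}

\begin{lem}\label{lem minimal}
Let $R$ be a discrete valuation ring whose fraction field $K$ has characteristic zero, and let $Q$ be a system over $R$ with $\Delta(Q)\neq0$. Suppose that the valuation of $\Delta(Q)$ is minimal among all systems over $R$ that are equivalent to $Q$ over $K$. Then the reduction of $Q$ is balanced over the residue field.
\end{lem}

\begin{proof}
Let $U$ and $W$ be as in the definition, with $c=\codim U$ and $s=\dim W$. After a change of coordinates over $R$, we may assume that $U$ is given by $x_1=\dots=x_c=0$, and that the reductions of $Q_1,\dots,Q_s$ vanish on $U$. Let $\pi$ be a uniformizer. Replace $x_i$ by $\pi x_i$ for $i\le c$, and then divide $Q_1,\dots,Q_s$ by $\pi$. The resulting system is still defined over $R$. By \eqref{eq Delta}, the valuation of $\Delta$ has changed by $m(2c/N-s/r)$. By minimality, this number is non-negative.
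\end{proof}

\begin{prop}\label{prop local}
Let $Q$ be a semistable system over a number field $k$, with $\lambda:=N/(2r)>8$.
\begin{enumerate}
\item\label{local a} With respect to any embedding $k\subset\C$, we have $\dim Z_\rho\le\rho/\lambda$ for all $\rho\ge0$.
\item\label{local b} There is an extension $k'/k$ of odd degree such that $Q$ has a nonsingular zero over the completion of $k'$ at every finite place and at every complex place.
\end{enumerate}
\end{prop}

\begin{proof}
\ref{local a} \ View $Q$ as a system over $\C[[\pi]]$. Then $\Delta(Q)$ is a unit, so $Q$ is balanced over $\C$ by Lemma~\ref{lem minimal}. Now apply Lemma~\ref{lem rank loci}.

\smallskip

\ref{local b} \ For almost all finite places $v$ of $k$, the system is integral at $v$, and the loci $\{\rk M_\alpha\le\rho\}$ of its reduction have the same dimensions as the $Z_\rho$. In particular, the linear space $\{M_\alpha=0\}$ is zero. By \ref{local a}, Lemma~\ref{lem finite field}, and Hensel's lemma, $Q$ has a nonsingular zero over $k_v$ for all finite places $v$ outside a finite set $\Sigma$.

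Let $v\in\Sigma$, and let $K$ be the union of the unramified extensions of $k_v$ of odd degree. This is a discretely valued field with infinite perfect residue field $E$. Choose a system $Q'$ over its valuation ring that is equivalent to $Q$ and minimal in the sense of Lemma~\ref{lem minimal}. The reduction of $Q'$ is balanced over $E$, so Lemma~\ref{lem rank loci} applies to it and gives $\dim Y_\rho\le\rho/4$. Hence the hypotheses of Lemma~\ref{lem finite field} hold over every finite subfield of $E$ over which the reduction is defined, with $C$ independent of the subfield. So the reduction has a nonsingular zero over $E$, which lifts to the henselian field $K$. Thus $Q$ has a nonsingular zero over the unramified extension of $k_v$ of some odd degree $m_v$.

By the Chinese remainder theorem, there is a monic polynomial of degree $\prod_{v\in\Sigma}m_v$ over the integers of $k$ that is irreducible modulo every $v\in\Sigma$. Let $k'$ be generated by one of its roots. Every $v\in\Sigma$ is inert in $k'$, so $Q$ has a nonsingular zero at every finite place of $k'$. In particular, the variety of nonsingular zeros is non-empty, and so it has a point at every complex place.
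\end{proof}

%------------------------------------------------------------
\section{Exponential sums and global zeros}\label{sec zeros}
%------------------------------------------------------------

We now pass from local zeros to global ones. The main step is a mean value estimate for the exponential sum attached to a system with small rank loci. Together with the results of Section~\ref{sec balanced}, it yields zeros of odd degree over totally imaginary number fields.

In the first two subsections we work in the following situation.

\begin{hyp}\label{hyp}
The system $Q$ has integer coefficients, and there is a real number $\lambda>8$ such that $\dim Z_\rho\le\rho/\lambda$ for all $\rho\ge0$.
\end{hyp}

The case $\rho=0$ says that $\alpha\mapsto M_\alpha$ is injective, and the case $\rho=N$ gives $N>8r$.

We write $|\cdot|$ for the maximum norm, $\|\cdot\|$ for the corresponding distance to the nearest integer vector, and $\mathbf e(z)=\exp(2\pi iz)$. Fix a smooth function $w\ge0$ on $\R^N$ supported in $|x|\le1/2$. For $T\ge2$ and $\alpha\in\R^r$, put
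\begin{equation}\label{eq S}
S(\alpha)=T^{-N}\sum_{x\in\Z^N}w(x/T)\,\mathbf e(\alpha\cdot Q(x)),
\end{equation}
and for $Y\ge1$ put
\[
\B_\alpha(Y)=\{h\in\Z^N\mid |h|\le Y,\ \|M_\alpha h\|\le1/T\}.
\]
Implied constants may depend on $Q$ and $w$.

\subsection{Ranks at different scales}

We will twice use the following observation.
\begin{itemize}
\item[$(*)$] Suppose that a set of vectors $h\in\Z^N$ lies in a cube of side $Y$, and that the vectors $M_\alpha h$ lie in a cube of side $1/T$ modulo $\Z^N$. Then the set has at most $\#\B_\alpha(Y)$ elements.
\end{itemize}
Indeed, subtracting one of its elements maps the set into $\B_\alpha(Y)$. The next lemma is a form of Weyl's inequality, and holds for any system over $\Z$.

\begin{lem}\label{lem Weyl}
We have $|S(\alpha)|^2\ll T^{-N}\,\#\B_\alpha(T)$.
\end{lem}

\begin{proof}
Expanding the square and applying Poisson summation to the inner sum, we find
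\begin{align*}
|S(\alpha)|^2&\le T^{-2N}\sum_{|h|\le T}\Bigl|\sum_x w\Bigl(\frac{x+h}{T}\Bigr)w\Bigl(\frac xT\Bigr)\mathbf e(x^{\mathsf T}M_\alpha h)\Bigr|\\
&\ll T^{-N}\sum_{|h|\le T}\bigl(1+T\|M_\alpha h\|\bigr)^{-N-1}.
\end{align*}
Sort the vectors $h$ according to the cube $T^{-1}(m+[0,1)^N)$, $m\in\Z^N$, that contains the representative of $M_\alpha h$ in $[-\frac12,\frac12)^N$. By $(*)$, each $m$ accounts for at most $2^N\#\B_\alpha(T)$ vectors. The lemma follows, since $\sum_m(1+|m|)^{-N-1}$ converges.
\end{proof}

Now fix a positive integer $J$ and put $H=T^{1/J}$. Implied constants may also depend on $J$, and we assume that $T$ is large in terms of $Q$ and $J$.

\begin{Def}
Let $1\le j\le J$. A \emph{frame for $\alpha$ at scale $j$} is a sequence $h_1,\dots,h_s$ in $\B_\alpha(H^j)$, of the greatest possible length, such that each $h_i$ has Euclidean distance at least $H^{j-1}$ from the real span of $h_1,\dots,h_{i-1}$. The \emph{rank of $\alpha$ at scale $j$} is $\rho_j(\alpha)=N-s$.
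\end{Def}

\begin{lem}\label{lem profile}
We have $|S(\alpha)|^2\ll H^{-(\rho_1(\alpha)+\dots+\rho_J(\alpha))}$.
\end{lem}

\begin{proof}
A frame cannot be prolonged, so $\B_\alpha(H^j)$ lies within distance $H^{j-1}$ of a subspace of dimension $N-\rho_j(\alpha)$. It is therefore covered by $O(H^{N-\rho_j(\alpha)})$ cubes of side $H^{j-1}$. By $(*)$, each of these contains at most $2^N\#\B_\alpha(H^{j-1})$ of its points. Since $\#\B_\alpha(1)\le3^N$, induction on $j$ gives $\#\B_\alpha(T)\ll T^NH^{-\sum_j\rho_j(\alpha)}$. Now apply Lemma~\ref{lem Weyl}.
\end{proof}

The following lemma restricts the direction from one point of small rank to a nearby one.

\begin{lem}\label{lem repulsion}
There is an integer $J_0\ge2$, depending only on $Q$, with the following property. Let $1\le j\le J-J_0$ and $l\in\{2j+1,2j+2\}$. Suppose that $\rho_j(\alpha)=\rho_j(\alpha')=\rho$ and $|\alpha-\alpha'|\le H^{-l}$. Then $\gamma:=H^l(\alpha-\alpha')$ lies within distance $O(H^{-1})$ of $Z_{2\rho}\cap\R^r$.
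\end{lem}

\begin{proof}
We may assume that $2\rho<N$, since otherwise $Z_{2\rho}=\C^r$. By the {\L}ojasiewicz inequality (\cite[Corollary~2.6.7]{BCR}), there is a positive integer $\kappa$, depending only on $Q$, such that for $|\gamma|\le1$ we have
\begin{equation}\label{eq Loj}
\operatorname{dist}(\gamma,Z_{2\rho}\cap\R^r)^\kappa\ll\max\{|\mu|\ :\ \mu\text{ is a minor of }M_\gamma\text{ of size }2\rho+1\}.
\end{equation}
Put $J_0=2N+2+\kappa$.

Let $h\in\B_\alpha(H^j)$ and $h'\in\B_{\alpha'}(H^j)$. By symmetry,
\[
h'^{\mathsf T}M_{\alpha-\alpha'}h=h'^{\mathsf T}(M_\alpha h)-h^{\mathsf T}(M_{\alpha'}h').
\]
The right side is within $O(H^{j-J})$ of an integer. The left side is $O(H^{2j-l})=O(H^{-1})$. As $H$ is large, that integer is zero. Hence
\begin{equation}\label{eq small}
h'^{\mathsf T}M_\gamma h\ll H^{l+j-J}.
\end{equation}

Let $U$ be the real span of a frame $h_1,\dots,h_s$ for $\alpha$ at scale $j$, and define $U'$ in the same way for $\alpha'$. Both spaces have codimension $\rho$. The $h_i$ have length $O(H^j)$, and they span a parallelepiped of volume at least $H^{s(j-1)}$. By Cramer's rule, a unit vector of $U$ is a linear combination of the $h_i$ with coefficients $O(H^{N-j})$. The same holds for $U'$. So \eqref{eq small} gives
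\[
y^{\mathsf T}M_\gamma x\ll H^{2N-2j}H^{l+j-J}\le H^{2N+2+j-J}\le H^{-\kappa}
\]
for unit vectors $x\in U$ and $y\in U'$. In other words, $\Pi'M_\gamma\Pi=O(H^{-\kappa})$, where $\Pi$ and $\Pi'$ are the orthogonal projections onto $U$ and $U'$. On the other hand,
\[
M_\gamma-\Pi'M_\gamma\Pi=(1-\Pi')M_\gamma+\Pi'M_\gamma(1-\Pi)
\]
has rank at most $2\rho$. Since the entries of $M_\gamma$ are bounded, its minors of size $2\rho+1$ are $O(H^{-\kappa})$. The assertion follows from \eqref{eq Loj}.
\end{proof}

\subsection{A mean value estimate}

\begin{prop}\label{prop mean}
Under Hypothesis~\ref{hyp}, for every $\epsilon>0$ we have
\[
\int_{[0,1]^r}|S(\alpha)|^{8/\lambda}\,d\alpha\ll_\epsilon T^{-2r+\epsilon}.
\]
\end{prop}

\begin{proof}
Choose $J>J_0$ with $2J_0r/J\le\epsilon$. We may assume that $T$ is large. Fix integers $\rho_1,\dots,\rho_J$ between $0$ and $N$, and let $E$ be the set of $\alpha\in[0,1]^r$ with $\rho_j(\alpha)=\rho_j$ for all $j$. These sets are semialgebraic, and their number does not depend on $T$. So it suffices to bound the integral over $E$.

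For $0\le l\le2J$, let $\nu_l$ be the least number of cubes of side $H^{-l}$ needed to cover $E$. Then $\nu_0\le1$, and trivially $\nu_{l+1}\ll H^r\nu_l$. We claim that
\begin{equation}\label{eq branching}
\nu_{l+1}\ll H^{2\rho_j/\lambda}\nu_l\qquad\text{if }l\in\{2j+1,2j+2\}\text{ and }1\le j\le J-J_0.
\end{equation}
To see this, take a cube of side $H^{-l}$ that contains a point $\alpha'\in E$. For every other point $\alpha\in E$ in that cube, the vector $H^l(\alpha-\alpha')$ has norm at most $1$, and by Lemma~\ref{lem repulsion} it is within $O(H^{-1})$ of $Z_{2\rho_j}\cap\R^r$. This real algebraic set has dimension at most $2\rho_j/\lambda$. A bounded part of a real algebraic set of dimension $\delta$ can be covered by $O(H^\delta)$ cubes of side $H^{-1}$ (see \cite[Chapter~5]{YC}), and hence so can its $O(H^{-1})$-neighborhood. Rescaling by $H^{-l}$ proves the claim.

The estimate \eqref{eq branching} applies to all but $2J_0$ of the values $l=0,\dots,2J-1$, and it involves each $j$ at most twice. Therefore
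\[
\nu_{2J}\ll H^{2J_0r+(4/\lambda)\sum_j\rho_j}.
\]
The measure of $E$ is at most $T^{-2r}\nu_{2J}$. On $E$ we have $|S|^{8/\lambda}\ll H^{-(4/\lambda)\sum_j\rho_j}$, by Lemma~\ref{lem profile}. So the integral over $E$ is $\ll T^{-2r}H^{2J_0r}\le T^{-2r+\epsilon}$.
\end{proof}

Since $8/\lambda<1$, Proposition~\ref{prop arcs} of the appendix now gives:

\begin{cor}\label{cor Hasse}
Under Hypothesis~\ref{hyp}, suppose that $Q$ has a nonsingular zero over $\R$ and over every $\Q_p$. Then $Q$ has a non-trivial zero over $\Q$.
\end{cor}

\subsection{Zeros of odd degree}

To reduce to the semistable case we use a theorem of Kempf (\cite[Section~4]{Kempf}). Let a connected reductive group act linearly on a vector space over a perfect field $k$, and let $v$ be a $k$-rational vector at which all homogeneous invariants of positive degree vanish. Then some one-parameter subgroup defined over $k$ sends $v$ to $0$ in the limit.

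\begin{prop}\label{prop odd}
Let $k$ be a totally imaginary number field. Any $r$ quadratic forms over $k$ in $N>16r$ variables have a non-trivial common zero over an extension of $k$ of odd degree.
\end{prop}

\begin{proof}
We use induction on $r$, the case $r=0$ being clear. Let $Q$ be the given system.

\medskip

\emph{Case 1:} $Q$ is not semistable.

Apply Kempf's theorem, and diagonalize the one-parameter subgroup over $k$. After replacing $Q$ by an equivalent system, we obtain integers $a_1,\dots,a_N$ and $b_1,\dots,b_r$, each family having sum zero, such that $a_i+a_j\ge b_l+1$ whenever $x_ix_j$ occurs in $Q_l$. For $s\in\R$ put
\[
N(s)=\#\{i\mid a_i\le s\},\qquad r(s)=\#\{l\mid b_l+1\le2s\}.
\]
Then
\[
\int_\R\Bigl(\frac{N(s)}N-\frac{r(s)}r\Bigr)ds=\frac1r\sum_l\frac{b_l+1}2-\frac1N\sum_ia_i=\frac12 .
\]
So $N(s)/N>r(s)/r$ for some $s$. For this $s$ we have $r(s)<r$ and $N(s)>16\,r(s)$. Set $x_i=0$ whenever $a_i>s$. This leaves $N(s)$ variables and at most $r(s)$ non-zero forms, so the inductive hypothesis applies.

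\medskip

\emph{Case 2:} $Q$ is semistable.

Let $\lambda=N/(2r)>8$, let $k'$ be as in Proposition~\ref{prop local}\ref{local b}, and let $d=[k':\Q]$. Expanding in a $\Q$-basis of $k'$ and clearing denominators, we obtain a system $\widetilde Q$ of $dr$ forms in $dN$ variables over $\Z$. Its zeros over a field $E\supseteq\Q$ correspond to the zeros of $Q$ over $k'\otimes_\Q E$. Since $k'$ has no real place, $\widetilde Q$ has a nonsingular zero over $\R$ and over every $\Q_p$.

Over $\C$, the system $\widetilde Q$ is equivalent to the $d$ conjugates $Q^\sigma$, written in disjoint sets of variables. So its locus $Z_\rho$ is the union of the products $\prod_\sigma Z_{\rho_\sigma}(Q^\sigma)$ with $\sum_\sigma\rho_\sigma=\rho$. By Proposition~\ref{prop local}\ref{local a}, this has dimension at most $\rho/\lambda$. Thus Corollary~\ref{cor Hasse} applies to $\widetilde Q$, and $Q$ has a non-trivial zero over $k'$.
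\end{proof}

%------------------------------------------------------------
\section{Admissible groups over function fields}\label{sec adm}
%------------------------------------------------------------

Suppose that $G$ is admissible over $F$, and let $P$ be a Sylow $2$-subgroup of $G$. By taking the $2$-primary component of the class of the division algebra, we obtain a class $\xi\in\Br(F)$ of index $|P|$ that is split by a Galois extension with group $G$. In this section we bound the index of $\xi$ in terms of its period, and its period in terms of $G$. For the standard facts on Brauer groups that we use, see \cite{GS} and \cite{CTS}.

The first bound follows from Proposition~\ref{prop odd}, by the argument of \cite{Leep}.

\begin{lem}\label{lem index}
Let $F$ be a finitely generated field of transcendence degree $n$ over $\Q$, and let $c=2^{n+3}-1$. If $\xi\in\Br(F)$ has $2$-power period, then $\ind(\xi)$ divides $2\per(\xi)^c$.
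\end{lem}

\begin{proof}
It suffices to show that $\ind(\xi)$ divides $\per(\xi)^c$ when $\sqrt{-1}\in F$. In that case, the algebraic closure $k$ of $\Q$ in $F$ is a totally imaginary number field.

We first show that a quadratic form $\varphi$ over $F$ of dimension $s>2^{n+4}$ is isotropic. Write $F$ as an extension of $k(t_1,\dots,t_n)$ of finite degree $m$. Expanding in a basis and clearing denominators turns $\varphi$ into $m$ forms in $ms$ variables over $k[t_1,\dots,t_n]$. Say that their coefficients have degree at most $b$. For each variable, substitute a polynomial with unknown coefficients, of degree less than $a$ in every $t_i$. We obtain at most $m(2a+b)^n$ quadratic forms over $k$ in $msa^n$ unknowns. For large $a$, Proposition~\ref{prop odd} provides a non-trivial zero over an extension $k'/k$ of odd degree. Since $k$ is algebraically closed in $F$, the ring $F\otimes_kk'$ is a field. It has odd degree over $F$, and $\varphi$ is isotropic over it. By Springer's theorem (\cite[Chapter~VII]{Lam}), $\varphi$ is isotropic over $F$.

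Now let $\xi$ have period $2$. By Merkurjev's theorem, $\xi$ is a sum of classes of quaternion algebras. It is therefore the Clifford invariant of an anisotropic form of even dimension $2s'$ and trivial discriminant. By the above, $s'\le2^{n+3}$. The Clifford algebra of such a form is a $2\times2$ matrix algebra over an algebra of degree $2^{s'-1}$ (\cite[Chapter~V]{Lam}). So $\ind(\xi)$ divides $2^c$.

If $\xi$ has period $2^j$ with $j>1$, then $2^{j-1}\xi$ is split by an extension of degree dividing $2^c$. Over that extension the period of $\xi$ divides $2^{j-1}$, and we conclude by induction on $j$.
\end{proof}

We next turn to the period.

\begin{lem}\label{lem residues}
Let $X$ be a smooth integral variety over a field of characteristic zero, with function field $F$. Let $\xi\in\Br(F)$ have $2$-power period and be split by a Galois extension $L/F$ with group $G$. Let $e$ be the exponent of a Sylow $2$-subgroup of $G$.
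\begin{enumerate}
\item\label{res a} The class $e^2\xi$ lies in $\Br(X)$.
\item\label{res b} Let $x$ be a point of an open set $U\subseteq X$ with $\xi\in\Br(U)$. Suppose that $x$ has codimension one, or that the normalization of $X$ in $L$ is \'etale over $x$. Then $\xi(x)$ is split by a Galois extension of $\kappa(x)$ whose group is a subquotient of $G$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Y$ be the normalization of $X$ in $L$. For $y\in Y$ over $x\in X$, the extension $\kappa(y)/\kappa(x)$ is Galois, and its group is a subquotient of $G$.

For \ref{res a}, let $x$ have codimension one, and let $\chi\in H^1(\kappa(x),\Q/\Z)$ be the residue of $\xi$ at $x$. The inertia group at $y$ is cyclic, say of order $i$, so the $2$-part of $i$ divides $e$. The residue of $\xi_L=0$ at $y$ is the restriction of $i\chi$ to $\kappa(y)$. Hence $i\chi$ is a character of a subquotient of $G$. Its order is a power of $2$, and so divides $e$. Thus $e^2\chi=0$. As this holds for every $x$ of codimension one, \ref{res a} follows from purity for the Brauer group.

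In \ref{res b}, the local ring of $Y$ at $y$ is regular, so its Brauer group injects into $\Br(L)$. Hence $\xi$ vanishes over that ring, and therefore over $\kappa(y)$.
\end{proof}

\begin{prop}\label{prop period}
Let $k$ be a number field with only one prime above $2$, and let $F=k(t_1,\dots,t_n)$. With $\xi$, $G$, and $e$ as in Lemma~\ref{lem residues}, the period of $\xi$ divides $e^2$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem residues}\ref{res a}, $e^2\xi$ lies in $\Br(\mathbb P^n_k)=\Br(k)$. Choose a rational point $x\in\mathbb P^n(k)$ to which Lemma~\ref{lem residues}\ref{res b} applies. Then $e^2\xi=e^2\xi(x)$, and $\xi(x)$ is split by a Galois extension $l/k$ whose group is a subquotient of $G$.

The invariant of $\xi(x)$ at a place $v$ is killed by the order of a Sylow $2$-subgroup $P_v$ of a decomposition group of $l/k$ at $v$. If $v$ is finite and prime to $2$, then $P_v$ is the group of a tamely ramified extension of local fields, and so it is metacyclic. If $v$ is archimedean, then $P_v$ is cyclic. In both cases $|P_v|$ divides $e^2$. So $e^2\xi(x)$ has a non-zero invariant at no more than one place. Since its invariants sum to zero, they all vanish, and $e^2\xi(x)=0$.
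\end{proof}

Lemma~\ref{lem index} and Proposition~\ref{prop period}, applied to a class $\xi$ of index $|P|$, give the main result.

\begin{thm}\label{thm main}
Let $k$ be a number field with only one prime above $2$, for example $k=\Q$. Let $G$ be admissible over $k(t_1,\dots,t_n)$, and let $P$ be a Sylow $2$-subgroup of $G$, of exponent $e$. Then
\[
|P|\le 2\,e^{\,2^{n+4}-2}.
\]
In particular, $|P|\le2e^{30}$ if $n=1$.
\end{thm}

\begin{cor}\label{cor groups}
The following groups are not admissible over $\Q(t)$:
\begin{enumerate}
\item $(\Z/2\Z)^m$ and $\mathrm{SL}_2(\F_{2^m})$, for $m\ge32$;
\item $S_m$ and $A_m$, for $m\ge218$.
\end{enumerate}
\end{cor}

\begin{proof}
In (a), we have $|P|=2^m$ and $e=2$. In (b), let $2^j\le m<2^{j+1}$, so that $e\le2^j$. It suffices to show that the $2$-adic valuation of $m!/2$ exceeds $30j+1$. If $j=7$, this valuation is at least that of $218!/2$, which is $212$. If $j\ge8$, it is at least $2^j-2>30j+1$.
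\end{proof}

For elementary abelian groups, the hypotheses on the field can be weakened.

\begin{thm}\label{thm general}
Let $X$ be a smooth projective geometrically integral variety over any number field $k$. Assume one of the following:
\begin{enumerate}
\item\label{gen a} the $2$-primary part of the cokernel of $\Br(k)\to\Br(X)$ is finite;
\item\label{gen b} $X$ is a curve, and the $2$-primary part of the Tate--Shafarevich group of its Jacobian $A$ is finite.
\end{enumerate}
Then $(\Z/2\Z)^m$ is admissible over $k(X)$ for only finitely many $m$.
\end{thm}

\begin{proof}
Let $\xi\in\Br(k(X))$ be split by a Galois extension with group $(\Z/2\Z)^m$. By Lemma~\ref{lem index}, it suffices to bound the period of $\xi$ in terms of $X$ alone. By Lemma~\ref{lem residues}\ref{res a}, the class $\eta=4\xi$ lies in $\Br(X)$. Let $b$ be the order of the finite group in the hypothesis.

An extension of $\Q_p$ or $\R$ of degree at most $h$ has at most $2^{h+2}$ square classes. Over such a field, a Brauer class that is split by a multiquadratic extension is therefore killed by $2^{h+2}$. By the Hasse principle for Brauer classes, the same is true over a number field of degree at most $h$.

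\smallskip

\ref{gen a} \ Choose a finite surjection from $X$ to a projective space, say of degree $d$, and put $h=d[k:\Q]$. Every dense open subset of $X$ contains a closed point $x$ of degree at most $d$. By Lemma~\ref{lem residues}\ref{res b}, we can choose $x$ so that $2^{h+2}\eta(x)=0$. Now $b\eta$ is the image of some $\eta_0\in\Br(k)$. The class $2^{h+2}\eta_0$ is split by $\kappa(x)$, and so is killed by $d!$. Hence $d!\,2^{h+2}b\eta=0$.

\smallskip

\ref{gen b} \ Choose a non-zero effective divisor $D$ on $X$ whose degree $d$ is at least the genus, and again put $h=d[k:\Q]$. Write $X_v$ for the base change of $X$ to $k_v$. For a finite place $v$, evaluation at closed points defines a pairing $\Br(X_v)\times\Pic(X_v)\to\Q/\Z$, whose left kernel is zero by a theorem of Lichtenbaum (\cite{Lich}). By Lemma~\ref{lem residues}\ref{res b}, the class $2^{h+2}\eta$ vanishes at every closed point of $X_v$ of degree at most $d$. For any divisor $E$ on $X_v$, the divisor $dE-(\deg E)D+D$ has degree $d$, so by Riemann--Roch it is equivalent to an effective divisor. Hence $\eta':=2^{h+2}d\eta$ pairs trivially with $E$, and so $\eta'$ vanishes on $X_v$. It also vanishes on $X_v$ for archimedean $v$, since there $\Br(X_v)$ is killed by $2$, by Tsen's theorem.

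Consider the exact sequence $\Br(k)\to\Br(X)\to H^1(k,\Pic X_{\bar k})$. The map $H^1(k,A)\to H^1(k,\Pic X_{\bar k})$ is surjective with kernel killed by $d$, and likewise over each $k_v$. Lift the image of $\eta'$ to a $2$-primary class $\zeta\in H^1(k,A)$. Then $d\zeta$ is locally trivial, so $bd\zeta=0$. Thus $bd\eta'$ comes from a class $\eta_0\in\Br(k)$. Since $\eta_0$ vanishes on every $X_v$, evaluation on $D$ shows that $d\eta_0$ is locally trivial, and hence zero. So $bd^2\eta'=0$.
\end{proof}

\begin{ex}
Condition \ref{gen a} holds for projective space. So over every rational function field over a number field, some finite groups are not admissible. The condition holds more generally for geometrically rationally connected varieties (\cite{CTS}), and also for K3 surfaces (\cite{SZ}).
\end{ex}

\begin{ex}\label{ex rank four}
A standard construction shows that $(\Z/2\Z)^4$ is admissible over $\Q(t)$. Let $l=\Q(\zeta_5)$, and let $\sigma$ generate its Galois group. Let $D$ be the division algebra over $\Q$ with invariants $1/4$ at $11$, $-1/4$ at $31$, and zero elsewhere. The field $\Q(\sqrt{-1},\sqrt{341})$ has local degree $4$ at both primes, so it is a maximal subfield of $D$. Both primes split completely in $l$, so $D\otimes l$ is a division algebra. The skew polynomial ring $(D\otimes l)[y;1\otimes\sigma]$ is thus a domain, with center $\Q[t]$ for $t=y^4$. Its ring of central fractions is a division algebra of degree $16$ over $\Q(t)$, with maximal subfield $\Q(\sqrt{-1},\sqrt{341},\sqrt5,y^2)$. So the largest $m$ for which $(\Z/2\Z)^m$ is admissible over $\Q(t)$ satisfies $4\le m\le31$.
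\end{ex}

%------------------------------------------------------------
\appendix
\section{Major and minor arcs}
%------------------------------------------------------------

Here we explain how a mean value estimate leads to rational zeros. The method is standard (see \cite{Birch}, \cite{Dav}, and \cite[Section~2]{RM}), but the hypotheses in those references differ from ours, so we give the proof.

Throughout, $Q$ is a system over $\Z$ such that $N>2r$ and $\alpha\mapsto M_\alpha$ is injective, and $S$ is the sum \eqref{eq S}. Put $\delta=1/(2r+4)$. For $1\le Y\le T^\delta$, let $\M(Y)\subseteq(\R/\Z)^r$ be the set of points
\[
a/d+T^{-2}\gamma,\qquad 1\le d\le Y,\quad a\in(\Z/d\Z)^r,\quad\gcd(a,d)=1,\quad|\gamma|\le Y.
\]
The boxes around distinct points $a/d$ are disjoint, because $T^{-2\delta}>2T^{\delta-2}$.

\begin{lem}\label{lem minor}
If $\alpha\notin\M(Y)$, then $|S(\alpha)|\ll Y^{-1/(2r)}$.
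\end{lem}

\begin{proof}
Suppose that $K:=|S(\alpha)|^{-2}\le cY^{1/r}$, where $c>0$ is a sufficiently small constant. We show that $\alpha\in\M(Y)$. Note that $T/K\ge1/c$.

Let $\theta$ be an entry of $M_\alpha$, in column $i$. By Lemma~\ref{lem Weyl}, some line parallel to the $i$-th axis contains $\gg T/K$ points of $\B_\alpha(T)$. Taking differences, we find $\gg T/K$ integers $u$ with $|u|\le2T$ and $\|u\theta\|\le2/T$. By Dirichlet's theorem, there is a reduced fraction $b/f$ with $1\le f\le8T$ and $|\theta-b/f|\le1/(8Tf)$. Each of the above integers $u$ satisfies
\begin{equation}\label{eq residue}
f\,\|ub/f\|\le 2f/T+1/4 .
\end{equation}
So they lie in $O(1)$ residue classes modulo $f$. Hence $T/K\ll T/f+1$, and since $c$ is small, $f\ll K$. The right side of \eqref{eq residue} is then less than $1$, so $f$ divides $u$ and $\|u\theta\|=|u|\,|\theta-b/f|$. Taking $|u|\gg T/K$ gives $|\theta-b/f|\ll KT^{-2}$.

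By injectivity, the coordinates of $\alpha$ are fixed rational linear combinations of $r$ of the entries of $M_\alpha$. So $\alpha=a/d+T^{-2}\gamma$ with $d\ll K^r$ and $|\gamma|\ll K$. For small $c$, this point lies in $\M(Y)$.
\end{proof}

\begin{prop}\label{prop arcs}
Suppose that there is a number $0<\vartheta<1$ such that $\int_{[0,1]^r}|S|^\vartheta\ll_{w,\epsilon} T^{-2r+\epsilon}$ for every weight $w$ and every $\epsilon>0$. If $Q$ has a nonsingular zero over $\R$ and over every $\Q_p$, then it has a non-trivial zero over $\Q$.
\end{prop}

\begin{proof}
After scaling, there is a nonsingular real zero $x_0$ with $|x_0|<1/2$. Choose $w$ with $w(x_0)>0$, such that $Q\colon\R^N\to\R^r$ is a submersion on the support of $w$. Put
\[
g(a/d)=d^{-N}\sum_{x\bmod d}\mathbf e\bigl(a\cdot Q(x)/d\bigr),\qquad I(\gamma)=\int_{\R^N}w(x)\,\mathbf e(\gamma\cdot Q(x))\,dx.
\]
The image of the measure $w\,dx$ under $Q$ has a smooth compactly supported density that is positive at $0$, and $I$ is its Fourier transform. So $I$ is integrable, and $\mathfrak I:=\int I(\gamma)\,d\gamma>0$.

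Divide the sum \eqref{eq S} into residue classes modulo $d$, and compare each part with an integral. For $d,|\gamma|\le T^\delta$ this gives
\begin{equation}\label{eq major}
S(a/d+T^{-2}\gamma)=g(a/d)I(\gamma)+O(T^{2\delta-1}).
\end{equation}
When the error term is summed over $a/d$ and integrated over $\gamma$ in this range, it contributes $O(T^{(2r+3)\delta-1})=O(T^{-\delta})$. On the other hand, the hypothesis and Lemma~\ref{lem minor} give
\begin{equation}\label{eq minor}
T^{2r}\int_{\alpha\notin\M(Y)}|S(\alpha)|\,d\alpha\ll_\epsilon T^\epsilon\,Y^{-(1-\vartheta)/(2r)}.
\end{equation}

\smallskip

\emph{First step:} The series $\mathfrak S=\sum_{a/d}g(a/d)$ converges absolutely.

Given $Y\ge1$, define $T$ by $T^\delta=2Y$. The boxes with $Y<d\le2Y$ and $|\gamma|\le1$ are disjoint from each other and from $\M(Y)$. So \eqref{eq major} and \eqref{eq minor} yield
\[
\sum_{Y<d\le2Y}\ \sum_a|g(a/d)|\int_{|\gamma|\le1}|I(\gamma)|\,d\gamma\ll_\epsilon Y^{\epsilon/\delta-(1-\vartheta)/(2r)}+Y^{-1}.
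\]
The integral is a positive constant. For small $\epsilon$, the right side is bounded by a negative power of $Y$. Summing over $Y=1,2,4,\dots$ proves the claim.

\smallskip

\emph{Second step:} There is a non-trivial zero.

By absolute convergence and the Chinese remainder theorem, $\mathfrak S$ is the absolutely convergent product of the local densities
\[
\lim_{m\to\infty}p^{-m(N-r)}\,\#\{x\bmod p^m\mid Q(x)\equiv0\bmod p^m\}.
\]
Each of these is positive by Hensel's lemma, since there is a nonsingular zero in $\Z_p^N$. So $\mathfrak S>0$. Using \eqref{eq major} and \eqref{eq minor} with $Y=T^\delta$, we obtain
\[
\sum_{x\in\Z^N,\ Q(x)=0}w(x/T)=T^N\int_{[0,1]^r}S(\alpha)\,d\alpha=\bigl(\mathfrak S\,\mathfrak I+o(1)\bigr)T^{N-2r}
\]
as $T\to\infty$. Since $N>2r$, this is unbounded, and so $Q$ has an integral zero other than $0$.
\end{proof}

\end{document}
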